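\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cz}{\mu_{CZ}}
\newcommand{\Mt}{\widetilde M}
\newcommand{\At}{\widetilde A}
\newcommand{\fc}{\mathfrak c}
\newcommand{\oo}{\mathfrak o}
\newcommand{\M}{\mathcal M}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Cylindrical contact homology in dimension three:\\ Compactness and invariance without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe how holomorphic cylinders of index 1 and 2 can break in the symplectization of an arbitrary closed nondegenerate contact 3-manifold. The compactness theorem known for dynamically separated forms turns out to hold whenever there is no plane of index 1. We then show that the direct count of cylinders squares to zero as soon as such planes cancel algebraically, and that its homology depends only on the contact structure. This proves the conjecture of Eliashberg, Givental, and Hofer on cylindrical contact homology in dimension 3, with no restriction on Conley-Zehnder indices. Invariance rests on a second result: the contact homology of contractible orbits is nonzero exactly for universally tight contact structures, and it is then zero in negative degrees and $\Q$ in degree zero.
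\end{abstract}

\tableofcontents

\section{Motivation and results}

Eliashberg, Givental, and Hofer \cite{EGH} proposed a chain complex generated by good Reeb orbits, whose differential counts holomorphic cylinders. They conjectured that if no contractible orbit has degree $-1$, $0$, or $1$, then the differential squares to zero and the homology depends only on the contact structure; see \cite[Conjecture 1]{Ne}. Multiply covered curves are the obstacle to carrying this out with a generic almost complex structure.

In dimension 3, Nelson \cite{Ne} obtained the required regularity and compactness for dynamically separated forms and for forms without contractible orbits. Hutchings and Nelson \cite{HN} treated dynamically convex forms whose contractible orbits of Conley-Zehnder index 3 are embedded. De Oliveira and Salom\~ao \cite{dOS} recently proved $\partial^2=0$ when all contractible orbits have index at least 2, those of index 2 and 3 are embedded, and rigid planes cancel in pairs. In this paper we keep only the cancellation of planes, and we also prove invariance.

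\medskip
\noindent\textbf{Organization of the article.}
The rest of this section defines the chain complex and states the results. Section \ref{background} collects background. Compactness is proved in Section \ref{numerics}. Section \ref{local} shows that curves of bounded action cannot travel far. Section \ref{covers} applies this in the universal cover to obtain invariance.

\subsection{The chain complex}

Throughout, $(M,\xi)$ is a closed connected co-oriented contact 3-manifold, $\alpha$ is a nondegenerate contact form for $\xi$, and $J$ is a compatible complex structure on $\xi$, extended to $\R\times M$ by $J\partial_s=R_\alpha$. The pair $(\alpha,J)$ is \textbf{generic} if every simple curve other than a trivial cylinder is regular, and is immersed when its index is at most 2. For fixed $\alpha$ this holds for a residual set of $J$; see \cite[\S3.1]{Ne} and \cite[\S4]{HT}.

An orbit is \textbf{bad} if it is an even cover of a negative hyperbolic orbit, and \textbf{good} otherwise. For a free homotopy class $\fc$, let $C^{\fc}_*(\alpha)$ be the $\Q$-vector space generated by the good orbits in $\fc$. Let $\M_d(x;y)$ be the space of cylinders of index $d+1$ from $x$ to $y$, modulo translation. Writing $m$ for covering multiplicity and $\epsilon$ for the sign given by coherent orientations, set
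\[
\partial x=\sum_{y\text{ good}}\ \sum_{u\in\M_0(x;y)}\epsilon(u)\frac{m(x)}{m(u)}\,y .
\]
The other customary convention, with $m(y)$ in place of $m(x)$, gives an isomorphic complex.

\subsection{Summary of main results}

The first theorem makes no assumption on the Reeb dynamics. Buildings are defined in Section \ref{curves}.

\begin{theorem}[Compactness]\label{compact}
Let $(\alpha,J)$ be generic.
\begin{enumerate}[\em (a)]
\item Nontrivial cylinders have index at least $1$. Those of index $1$ or $2$ are regular, whether or not they are simple.
\item A building of index $1$ with at most one negative end is a single cylinder or a single simple plane. In particular, $\partial$ is well defined.
\item A limit of cylinders of index $2$ is one of the following:
\begin{enumerate}[\em (i)]
\item a cylinder of index $2$;
\item a pair of cylinders of index $1$;
\item a curve of index $2-k$ with $k+1\ge2$ negative ends, of which $k$ are capped by planes of index $1$. This curve is either an unbranched $k$-fold cover of a simple pair of pants of index $1$, or a pair of pants covering the trivial cylinder over a hyperbolic orbit.
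\end{enumerate}
\end{enumerate}
\end{theorem}

We obtain the conclusion called Condition (D) in \cite{Ne}.

\begin{corollary}[Condition (D)]\label{D}
Let $(\alpha,J)$ be generic, with no plane of index $1$. This holds for every dynamically convex form, and more generally if no contractible orbit has $\cz=2$ with respect to a spanning disk. Then
\[
\overline{\M}_1(x;z)\subseteq\M_1(x;z)\ \cup\ \bigcup_y\M_0(x;y)\times\M_0(y;z).
\]
\end{corollary}

When planes of index 1 exist, we ask only that they cancel:
\begin{enumerate}
\item[(P)] For every good orbit, the signed count of index 1 planes asymptotic to it is zero.
\end{enumerate}
Condition (P) says exactly that the differential of the contact homology algebra has no constant term.

\begin{theorem}[Existence and invariance]\label{invariance}
If a generic pair $(\alpha,J)$ satisfies {\em (P)}, then $\partial^2=0$. If $(\alpha',J')$ is a second such pair for $\xi$, then
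\[
H_*(C^{\fc}(\alpha),\partial)\cong H_*(C^{\fc}(\alpha'),\partial')
\]
for every free homotopy class $\fc$. The isomorphism preserves the $\Z/2$-grading, and the $\Z$-grading when $\fc$ is trivial.
\end{theorem}

Condition (P) is vacuous if no contractible orbit has degree $\cz-1=1$. Thus the conjecture holds in dimension 3, and its hypotheses in degrees $-1$ and $0$ are unnecessary. The assertion $\partial^2=0$ also confirms the expectations in \cite[Remark 1.4(b),(c)]{HN}.

The difficulty with invariance is that a cobordism between two forms may contain rigid planes, even if both forms satisfy (P). We neutralize these planes with the next theorem. Let $CH^\circ_*(M,\xi)$ be the homology of the contact homology algebra modulo the ideal generated by noncontractible orbits.

\begin{theorem}[Contractible orbits]\label{universal}
We have $CH^\circ_*(M,\xi)\neq0$ if and only if $\xi$ is universally tight. In that case $CH^\circ_*$ is $\Z$-graded, $CH^\circ_k=0$ for $k<0$, and $CH^\circ_0=\Q$.
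\end{theorem}

In particular, universally tight contact 3-manifolds have nonzero contact homology. So the tight examples with vanishing contact homology in \cite{Av,ALZ} all have overtwisted universal covers. Also, (P) can hold only for universally tight $\xi$.

\begin{remark}[Relationship to earlier work]
The index estimates of Section \ref{numerics} refine those of \cite{Ne,HN}, and buildings of type (iii) were found in the weakly convex case in \cite{dOS}. The embeddedness hypothesis of \cite{HN} serves to exclude one further degeneration by writhe bounds. We exclude it instead by intersecting with a trivial cylinder. For dynamically convex forms, the algebraic conclusions of Theorem \ref{invariance} could also be assembled from \cite{HN,Pa,Ch}. In Section \ref{covers} we use forms which are small on a prescribed set, in the spirit of the asymptotically dynamically convex manifolds of Lazarev \cite{La}. For such manifolds Chaidez \cite{Ch} proved uniqueness results for linearized homology. Here these forms are constructed only on covers of $M$.
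\end{remark}

\begin{remark}[Scope]
The differential $\partial$, Theorem \ref{compact}, and Corollary \ref{D} involve no virtual techniques. The proofs of Theorems \ref{invariance} and \ref{universal} use Pardon's main theorem \cite{Pa}, but only its statement, and only on closed manifolds. We do not claim that the isomorphism in Theorem \ref{invariance} is canonical, and we prove nothing in higher dimensions. Invariance over $\Z$ is false \cite{Cha}.
\end{remark}

\section{Curves, caps, and cobordisms}\label{background}

\subsection{Buildings and winding numbers}\label{curves}

A \textbf{curve} is a nonconstant finite energy holomorphic curve of genus 0 with exactly one positive end. It is \textbf{vertical} if it covers a trivial cylinder. A \textbf{building} is a finite tree of curves, in which the positive end of each curve except the top one is attached to a negative end of another. As in \cite{Pa}, trivial cylinders in symplectization levels are omitted. Limits of curves in the sense of \cite{BEHWZ} are buildings, and the index is additive. A \textbf{cap} is a building with no negative ends.

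An orbit $\gamma$ with a trivialization $\tau$ of $\xi$ has a rotation number $\theta$, and
\[
\cz(\gamma^k)=\lfloor k\theta\rfloor+\lceil k\theta\rceil .
\]
Here $\theta$ is irrational if $\gamma$ is elliptic, and $2\theta\in\Z$ if $\gamma$ is hyperbolic. We call an orbit or an end \textbf{even} or \textbf{odd} according to the parity of $\cz$. Even orbits are hyperbolic. A curve with positive end $\gamma_+$ and negative ends $\gamma_1,\dots,\gamma_n$ has
\begin{equation}\label{index}
\ind(u)=n-1+2c_\tau(u)+\cz(\gamma_+)-\sum_i\cz(\gamma_i).
\end{equation}

Suppose that $u$ is nonvertical. By \cite{HWZ1,HWZ2}, each end is eventually disjoint from the trivial cylinder over its orbit and has a winding number around it. These satisfy
\begin{equation}\label{wind}
w_+\le\lfloor\cz(\gamma_+)/2\rfloor,\qquad w_i\ge\lceil\cz(\gamma_i)/2\rceil ,
\end{equation}
and counting the zeros of the $\xi$-component of $du$ gives
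\begin{equation}\label{windpi}
n-1+c_\tau(u)+w_+-\sum_i w_i\ge0 .
\end{equation}

\subsection{The contact homology algebra}\label{pardon}

A \textbf{path} on a contact 3-manifold $Y$ is a family $(\lambda_s,J_s)_{s\in\R}$, constant for large $|s|$, such that $\lambda_s=f_s\lambda$ with $\partial_sf_s\ge0$. Its \textbf{top} and \textbf{bottom} are $\lambda_+$ and $\lambda_-$. It defines an almost complex structure on $\R\times Y$ which equals $J_s$ on $\xi$ and sends $\partial_s$ to $R_{\lambda_s}$. This structure is compatible with $d(e^s\lambda_s)$, so we obtain an exact cobordism. Multiplying a constant part of a path by a function of $s$ changes the almost complex structure only by a reparametrization of $s$.

The \textbf{energy} of a curve is $\int u^*d_Y\lambda_s$, where $d_Y$ is the differential along $Y$. Both $d_Y\lambda_s$ and $ds\wedge\partial_s\lambda_s$ are nonnegative on complex lines. So for a building whose positive end has action at most $E$, Stokes' theorem gives two bounds:
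\begin{itemize}
\item the total energy plus the total action of the negative ends is at most $E$;
\item every regular slice $\{s=\text{const}\}$ of each of its curves satisfies $\int\lambda_s\le E$.
\end{itemize}

For $Y$ closed and $\lambda$ nondegenerate, let $A(Y,\lambda)$ be the free graded commutative $\Q$-algebra on the orientation lines $\oo_\gamma$ of the good orbits. The action of a monomial is the sum of the actions of its factors. Curves are counted with an asymptotic marker at the positive end.

\begin{theorem}[Pardon {\cite[Theorem 1.1]{Pa}}]\label{Pardon}
After auxiliary choices there are virtual counts of buildings with the following properties.
\begin{enumerate}[\em (1)]
\item The counts in index $1$ define a derivation $d$ of $A(Y,\lambda)$ with $d^2=0$.
\item For a path with nondegenerate ends, and any auxiliary choices at these ends, the counts in index $0$ define a map of differential algebras $\Phi:A(Y,\lambda_+)\to A(Y,\lambda_-)$.
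\item If a family of paths with fixed ends joins $P$ to $P'$, then $\Phi_P-\Phi_{P'}=dK+Kd$, where $K$ counts disjoint unions of buildings for members of the family. The same holds if $P'$ is a broken path and $\Phi_{P'}$ is the composite of its two maps.
\item The virtual count is zero if the compactified moduli space is empty. It is the ordinary signed count if that space is regular of dimension zero.
\end{enumerate}
\end{theorem}

Let $I$ be the ideal generated by noncontractible orbits, and put $A^\circ=A/I$. A building with noncontractible positive end has a noncontractible negative end. Hence $d$, $\Phi$, and $K$ preserve every power of $I$.

For a constant path, $\Phi(\gamma)$ is $\gamma$ plus a polynomial in orbits of smaller action, so $\Phi$ is an isomorphism. Any two paths with the same ends are homotopic. It follows from (3), as in \cite[Lemma 1.2]{Pa}, that every $\Phi$ is a quasi-isomorphism on $A$, on $A^\circ$, and on $I/I^2$. By definition $CH^\circ_*=H_*(A^\circ)$.

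\section{Bounding buildings}\label{numerics}

In this section $(\alpha,J)$ is generic, so nontrivial simple curves have index at least 1.

\subsection{Index calculations}

\begin{lemma}\label{estimates}
Let $u$ be a curve with $n$ negative ends.
\begin{enumerate}[\em (a)]
\item If $u$ is vertical over a hyperbolic orbit, then $\ind(u)=n-1$. If $u$ is vertical over a simple elliptic orbit, with negative ends of multiplicities $m_i$, then
\[
\ind(u)=2\Big(\big\lfloor\textstyle\sum_i m_i\theta\big\rfloor-\sum_i\lfloor m_i\theta\rfloor\Big)\ge0.
\]
\item If $u$ is nonvertical and has $e$ even ends, then
\[
\ind(u)\ge2-e+2\Delta(u),\qquad\text{where }\Delta(u):=\lfloor\cz(\gamma_+)/2\rfloor-w_+\ge0 .
\]
\item Let $u$ be nonvertical with $\ell$ elliptic ends. Suppose it is a $k$-fold cover of the simple curve $v$, with $b$ interior branch points counted with multiplicity. Then
\[
\ind(u)\ge k\ind(v)+b-\ell(k-1).
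\]
In particular, $\ind(u)\ge1$ if $\ell\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is (\ref{index}). For (b), double (\ref{windpi}) and apply (\ref{wind}). Since there are $n+1-e$ odd ends, we get
\[
0\le\ind(u)+(n-1)-(n+1-e)-2\Delta(u).
\]
For (c), we have $c_\tau(u)=kc_\tau(v)$ and $-\chi(u)=-k\chi(v)+b$. An end of $u$ covering an end of $v$ at $\gamma$ with degree $j\le k$ contributes an error $\pm(\cz(\gamma^j)-j\cz(\gamma))$. This is zero if $\gamma$ is hyperbolic, and has absolute value at most $j-1$ otherwise.
\end{proof}

\begin{lemma}\label{caps}
Every cap has index at least $1$, and at least $2$ if its end is odd. A cap of index $1$ is a simple plane. The top curve $u$ of a cap of index $2$ is nonvertical and has $\Delta(u)=0$.
\end{lemma}

\begin{proof}
By (\ref{index}), the index of a cap has the opposite parity to its end. We induct on the number of curves. Suppose the top curve $u$ has $n$ negative ends, of which $q$ are odd. The caps below it have total index at least $n+q$.

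If $u$ is vertical, then $n\ge2$, and Lemma \ref{estimates}(a) gives total index at least $2n-1\ge3$. Otherwise let $p=1$ if the positive end is even and $p=0$ if it is odd. By Lemma \ref{estimates}(b), the total index is at least
\[
2-p+2q+2\Delta(u)\ge1.
\]
If the total is 2, then $p=0$ by parity, so $\Delta(u)=0$. If the total is 1, then $p=1$ and $q=0$, so $u$ has no elliptic end. Lemma \ref{estimates}(c) now forces $n=0$ and $k=1$.
\end{proof}

Consider a building with one negative end. Its \textbf{spine} is the chain of curves joining its two ends. A \textbf{block} is a curve of the spine together with the caps attached to it.

\begin{lemma}\label{blocks}
Every block has index at least $1$, with equality only for a cylinder. A block of index $2$ is a cylinder, or is as in Theorem \ref{compact}{\em (c)(iii)}, or consists of
\begin{enumerate}
\item[\em (iv)] a vertical pair of pants of index $0$ over an elliptic orbit, and a cap of index $2$.
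\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be the spine curve. Suppose it carries $n$ caps, of which $q$ have odd ends, and that $p$ of its two spine ends are even. By Lemma \ref{caps}, the index $i$ of the block satisfies $i\ge\ind(u)+n+q$.

\emph{Case 1: $u$ is vertical.} Then $n\ge1$. Over a hyperbolic orbit $\ind(u)=n$. Over an elliptic orbit $\ind(u)\ge0$ and $q=n$. Either way $i\ge2n\ge2$. Equality gives the vertical case of (iii), or (iv).

\emph{Case 2: $u$ is nonvertical with at most one elliptic end.} Then $\ind(u)\ge1$, so $i\ge1+n$. If $i=2$ and $n>0$, then $u$ is a pair of pants of index 1 and the cap is a plane of index 1. In the notation of Lemma \ref{estimates}(c) we get $b=0$. Hence $-1=k\chi(v)$, and $u$ is simple.

\emph{Case 3: $u$ is nonvertical with at least two elliptic ends.} Then $(2-p)+q\ge2$, and Lemma \ref{estimates}(b) gives
\[
i\ge2-p+2q\ge2+q .
\]
Suppose $i=2$ and $n>0$. Then $p=q=0$, all the caps are planes of index 1, and $\ind(u)=2-n$. The elliptic ends of $u$ are exactly its two spine ends. Every end of $u$ over an elliptic end of $v$ is elliptic, so the covering $u\to v$ is totally ramified at both spine ends. By Riemann-Hurwitz it has no other ramification. Thus $n=kn'$, where $v$ has $n'+1$ negative ends. Lemma \ref{estimates}(c) gives
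\[
2-kn'\ge k\ind(v)-2(k-1),
\]
that is, $\ind(v)+n'\le2$. So $\ind(v)=n'=1$, as in (iii).
\end{proof}

\subsection{The elliptic degeneration does not occur}

\begin{lemma}\label{noiv}
No sequence of cylinders converges to a building of type {\em (iv)}.
\end{lemma}

\begin{proof}
Let the pair of pants lie over the simple elliptic orbit $\gamma$. Denote its positive end by $\gamma^{a+b}$, its spine negative end by $\gamma^a$, and its capped end by $\gamma^b$. Since it has index 0,
\begin{equation}\label{floors}
\lfloor(a+b)\theta\rfloor=\lfloor a\theta\rfloor+\lfloor b\theta\rfloor .
\end{equation}
Choose a tubular neighborhood $N\cong S^1\times D^2$ of $\gamma$ inducing the trivialization $\tau$. By Lemma \ref{caps}, the top curve of the cap is nonvertical, and its positive end has winding number exactly $\lfloor b\theta\rfloor$. Choose a circle so far out on this end that the circle and everything beyond it project to the interior of $N$ and miss $\gamma$.

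Suppose that cylinders $u_j$ converge to the building. For large $j$ there is a corresponding circle in the domain of $u_j$. It bounds a disk, and its image winds $\lfloor b\theta\rfloor$ times around $\gamma$. The complement $\Sigma_j$ of the disk is mapped into $\R\times N$, because the projections to $M$ converge uniformly. Let $\nu:\Sigma_j\to D^2$ be the $D^2$-component of $u_j$.

The curve $u_j$ has positive energy, so it is nonvertical. By positivity of intersections with $\R\times\gamma$, the zeros of $\nu$ are isolated and count positively. Their total count is the difference of the winding numbers at the boundary and ends of $\Sigma_j$. By (\ref{wind}) and (\ref{floors}), it is at most
\[
\lfloor(a+b)\theta\rfloor-\lceil a\theta\rceil-\lfloor b\theta\rfloor=-1,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact} and Corollary \ref{D}]
The index of a building with one negative end is the sum of the indices of its blocks. So Lemmas \ref{caps}--\ref{noiv} give (b), (c), and the index bound in (a).

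Let $u$ be a cylinder of index 1 or 2, which is a $k$-fold cover of the simple cylinder $v$. If $\ind(v)\ge3$, then Lemma \ref{estimates}(c) gives $\ind(u)\ge k+2\ge3$. Hence $\ind(v)\le2$ and $v$ is immersed. The covering is unbranched, so $u$ is immersed too. An immersed genus 0 curve with $e$ even ends is regular if $\ind(u)>e-2$, by Wendl \cite[Theorem 1]{We}. This applies to $u$ and proves (a). Each $\M_0(x;y)$ is now compact and regular, hence finite. Finally, (iii) requires a plane of index 1, which gives the corollary.
\end{proof}

\section{Low energy and locality}\label{local}

Fix a metric on $M$ and lift it to the universal cover $\Mt$. Let $B_r\subset\Mt$ be the open ball of radius $r$ about a fixed point. We say that $(\alpha',J')$ is \textbf{$\delta$-close} to $(\alpha,J)$ if $\alpha'=\varphi\alpha$ with $\|\varphi-1\|_{C^1}<\delta$, and $\|J'-J\|_{C^0}<\delta$ on $\xi$. The resulting almost complex structures on $\R\times M$ are only $C^0$-close. For this reason we work with currents, following the compactness argument of \cite{Hu}.

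\subsection{Confining curves}

\begin{lemma}\label{thin}
Let $U$ be a contact $3$-manifold with data $(\lambda,J)$. Let $u_n$ be proper holomorphic curves in $(-1,1)\times U$, of any topology, for families $(\lambda^n_s,J^n_s)$ that are $\delta_n$-close to $(\lambda,J)$ for all $s$, where $\delta_n\to0$. Suppose that their slices satisfy $\int\lambda^n_s\le E$, their energies tend to $0$, and $u_n$ passes through $(0,p_n)$ with $p_n\to p\in U$. Then the Reeb trajectory of $p$ contains no embedded arc through $p$ in $U$ of duration greater than $E$.
\end{lemma}

\begin{proof}
The area form of $u_n$ is locally uniformly comparable to $ds\wedge\lambda^n_s+d_U\lambda^n_s$, so the areas are locally bounded. By the Federer-Fleming compactness theorem \cite[4.2.17]{Fe}, a subsequence converges to a closed integer rectifiable current $T$.

The almost complex structures are locally uniformly tamed by $\omega=d(e^s\lambda)$. The monotonicity lemma \cite[Proposition 4.3.1]{Si}, which requires only $C^0$ bounds, bounds $\int u_n^*\omega$ from below on any small ball about $(0,p)$. Hence $(0,p)$ lies in the support of $T$.

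Let $\eta$ be a 1-form vanishing on $\partial_s$ and $R_\lambda$. On the tangent planes of $u_n$, the quantity $|\eta|^2$ is bounded by a constant times the energy density, plus $o(1)$. By Cauchy-Schwarz, $T(\eta\wedge\zeta)=0$ for every compactly supported 1-form $\zeta$. So $T$ is tangent to the foliation spanned by $\partial_s$ and $R_\lambda$, and it is nonnegative on $ds\wedge\lambda$.

Since $T$ is closed, in a flow box it is an integral of plaques against a transverse measure. Since $T$ is integer rectifiable, this measure is a locally finite sum of atoms with positive integer weights. Therefore $T$ contains the whole leaf through $(0,p)$ with multiplicity at least 1. Let $\chi(s)\geq 0$ be a bump function and let $0\le\psi\le1$ be a compactly supported function on $U$ equal to 1 along a given embedded arc through $p$. Evaluating $T$ on $\chi\psi\,ds\wedge\lambda$ shows that the duration of the arc is at most $E$.
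\end{proof}

\begin{lemma}[Confinement]\label{confine}
Fix a nondegenerate pair $(\alpha,J)$ on $M$ and $E>0$. There are $D=D(E)$ and $\delta=\delta(E)>0$ with the following property, for every $r$.

Let $Y$ be $\Mt$, or a closed contact manifold containing a copy of $B_{r+D}$. Consider a building for paths on $Y$ which, over the shell $B_{r+D}\setminus\overline B_r$, have the form $(\kappa(s)\alpha_s,J_s)$. Here $\kappa(s)\ge\kappa_0>0$, and each $(\alpha_s,J_s)$ is $\delta$-close to $(\alpha,J)$. If the positive end lies in $B_r$ and has action at most $\kappa_0E$, then the building and its orbits lie over $B_{r+D}$.
\end{lemma}

\begin{proof}
Reparametrize $s$ so that, over the shell, the almost complex structures are those of $(\alpha_s,J_s)$. With respect to $\alpha_s$, the slices and the total energy over the shell are bounded by $E$.

By nondegeneracy, the closed orbits in $\Mt$ of action at most $E$ have a closed, deck invariant neighborhood $N$ which is a locally finite disjoint union of compact tubes. Choose $\ell$ larger than their diameters and larger than $(E+1)\max|R_\alpha|+1$.

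There are $\varepsilon,\delta>0$ such that a curve as above passing over a point $p\notin N$, with $B(p,\ell)$ in the shell, has energy at least $\varepsilon$ over $B(p,\ell)$. Otherwise take a sequence of counterexamples with $\varepsilon,\delta\to0$. After deck transformations, their points converge to a point which lies on no closed orbit of action at most $E$. Its trajectory contains an embedded arc of duration between $E$ and $E+1$, contradicting Lemma \ref{thin}.

Take an integer $n>E/\varepsilon$ and put $D=(4n+1)\ell$. The projection of the building, together with its orbits, is compact and connected. Suppose it leaves $B_{r+D}$. No component of $N$ crosses a shell of thickness $\ell$. So for each $j=0,\dots,n-1$, the building passes over a point $p_j\notin N$ at radius between $r+(4j+2)\ell$ and $r+(4j+3)\ell$. The balls $B(p_j,\ell)$ are disjoint and lie in the shell. Thus the energy is at least $n\varepsilon>E$, a contradiction.
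\end{proof}

\subsection{Vertical pairs of pants do not count}

Fabert \cite{Fa} showed by obstruction bundles that branched covers of trivial cylinders do not contribute to the differential. We need this for Pardon's counts in one case, and deduce it from Theorem \ref{Pardon}.

\begin{lemma}\label{pants}
Let $\gamma$ be a simple positive hyperbolic orbit of a nondegenerate pair $(\lambda,J)$ on a closed $3$-manifold $Y$. For all auxiliary choices, the coefficient of $\gamma^a\gamma^b$ in $d\gamma^{a+b}$ is zero.
\end{lemma}

\begin{proof}
Put $m=a+b$. We may assume $a\ne b$, since $\gamma^a$ has odd degree. Keep $J$ fixed on $\xi$. Let $\mathcal F$ be the space of forms $f\lambda$ such that $df=0$ at all points of $\gamma$ and the orbit $\gamma$ remains positive hyperbolic. The lines $\oo_{\gamma^j}$ form local systems on $\mathcal F$. For a nondegenerate form in $\mathcal F$, the coefficient in question is a map $n:\oo_{\gamma^m}\to\oo_{\gamma^a}\otimes\oo_{\gamma^b}\otimes\Q$. We claim that these maps are independent of auxiliary choices and extend to a locally constant section over $\mathcal F$.

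Fix $\lambda_0\in\mathcal F$, possibly degenerate away from $\gamma$, and fix $E$ greater than the action of $\gamma^m$. Choose a closed tube $N$ about $\gamma$ which meets no orbit of action at most $E$ except covers of $\gamma$. Consider paths in $\mathcal F$ with nondegenerate ends that are $C^\infty$-near the constant path $\lambda_0$. By Lemma \ref{thin}, a curve which passes over $\partial N$, and whose positive end has action at most $E$, has energy bounded away from zero.

On the other hand, the energy of a building from $\gamma^m$ to $\gamma^a,\gamma^b$ tends to zero as the path tends to $\lambda_0$. So every such building lies over $N$. All its orbits are covers of $\gamma$, and each of its curves with $k$ negative ends has index $k-1$. Comparing coefficients in $d\Phi=\Phi d$ therefore gives
\[
n_-\circ\Phi_m=(\Phi_a\otimes\Phi_b)\circ n_+,
\]
where $\Phi_j$ counts cylinders from $\gamma^j$ to $\gamma^j$.

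These cylinders also lie over $N$, and they converge to the trivial cylinder as the path tends to $\lambda_0$. Each is thus the graph of a section over the holomorphic cylinder $\R\times\gamma^j$. This section is in the kernel of a linear operator close to the invertible normal operator of the trivial cylinder, so it vanishes. Hence $\R\times\gamma^j$ is the only such cylinder, it is regular, and $\Phi_j$ is parallel transport of $\oo_{\gamma^j}$. Any two forms near $\lambda_0$ lie below a third form near $\lambda_0$, so the claim follows.

Now let $\mathbf A$ be the asymptotic operator of $\gamma$. For $t\in[0,1]$, the operator $e^{\pi tJ}\mathbf Ae^{-\pi tJ}$ differs from $\mathbf A$ by a symmetric zeroth order term, which vanishes at $t=0,1$. Prescribing the Hessian of $f$ along $\gamma$ realizes these operators by a loop in $\mathcal F$ based at $\lambda$.

The line $\oo_{\gamma^j}$ is the orientation line of a Cauchy-Riemann operator on a line bundle over the plane with the asymptotics of $\gamma^j$. Its index is odd, because $\gamma^j$ is even. Conjugating this operator by $e^{\pi tJ}$ shows that the monodromy of our loop is the action of $-1$ on its kernel and cokernel. The monodromy is therefore $-1$ on each of the three lines. Hence $n=-n$.
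\end{proof}

\section{Calculations in covers}\label{covers}

Write $\pi=\pi_1(M)$. We use two consequences of geometrization; see \cite{AFW}. First, $\pi$ is residually finite, so every ball $B_r$ embeds in a finite cover of $M$. Second, every prime summand of $M$ is covered by $S^3$, $\R^3$, or $\R\times S^2$. So every compact subset of $\Mt$ lies in the interior of a submanifold diffeomorphic to $S^3$ minus finitely many open balls.

If $\Mt$ is tight, then filling the boundary spheres of this submanifold by standard balls gives the standard contact $S^3$ \cite{El,Co}. In particular $c_1(\xi)$ vanishes on $\Mt$, and contractible orbits have an integer degree $\cz-1$.

\subsection{Hyperbolic forms}

Theorem \ref{Pardon} does not relate the virtual counts on $M$ to those on its covers. We get around this by making the counts geometric.

A nondegenerate form is \textbf{$L$-hyperbolic} if all its orbits of action at most $L$ are hyperbolic. Colin, Ghiggini, and Honda \cite[Theorem 2.5.2]{CGH} showed how to eliminate elliptic orbits; see \cite[\S2]{BH} for the version used here. Given a nondegenerate $\alpha$ and $L,\delta>0$, there is an $L$-hyperbolic form $\varphi\alpha$ with $\|\varphi-1\|_{C^1}<\delta$. Their modification is made in small tubes about elliptic orbits, and a further small perturbation gives nondegeneracy. Thus we may take $\varphi=1$ on a fixed small neighborhood of any given finite set of hyperbolic orbits.

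Let $(\alpha,J)$ be generic and $L$-hyperbolic. For any cover $Y$ of $M$, let $A_L^\circ(Y)$ be the free graded commutative algebra on the good contractible orbits in $Y$ of action at most $L$. Define $d\gamma$ by the signed count of nonvertical curves of index 1 with positive end $\gamma$ and good contractible negative ends.

\begin{lemma}\label{honest}
\begin{enumerate}[\em (a)]
\item Let $\gamma$ be a good orbit of action at most $L$ in a closed nondegenerate contact manifold. Suppose that all buildings with positive end $\gamma$ lie over an open set on which the data are pulled back from $(\alpha,J)$ by a local diffeomorphism. Then Pardon's $d\gamma$ is the signed count of nonvertical curves of index $1$. In particular, for finite covers $Y$, the algebra $A^\circ_L(Y)$ is a differential subalgebra of $A^\circ(Y,\alpha)$.
\item For covers $Y\to Y'\to M$, there is a map of differential algebras $p:A^\circ_L(Y)\to A^\circ_L(Y')$. It sends an orbit to its image if the image is good, and to zero otherwise. For $Y=\Mt$ and $Y'=M$, it is the quotient by the ideal generated by the elements $gx-x$, for $g\in\pi$.
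\end{enumerate}
\end{lemma}

\begin{proof}
(a) The curves in question project to curves in $\R\times M$ with the same linearized operators and with hyperbolic ends. By Lemma \ref{estimates}(a),(c), each has index at least 1. So a building of index 1 is a single curve. Its projection is either simple, hence regular, or a vertical pair of pants. The two kinds lie in different moduli spaces, since only the latter has zero energy. A vertical pair of pants over a simple negative hyperbolic orbit has a bad end. Over a simple positive hyperbolic orbit, its moduli space contributes zero by Lemma \ref{pants}. Now apply Theorem \ref{Pardon}(4).

(b) The fundamental group of the domain of a curve is generated by loops around its negative ends. So a marked curve in $Y'$ with contractible negative ends has a unique lift with a prescribed lift of its positive end and marker. Lifting identifies linearized operators and orientation lines, and lifts of good orbits are good. This proves $pd\gamma=dp\gamma$ if the image of $\gamma$ is good. If the image is bad, rotating the marker by one primitive period is a sign reversing bijection of the curves counted by $pd\gamma$. So $pd\gamma=0$.

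The same rotation shows that if a good orbit in $\Mt$ has bad image in $M$, then some element of its stabilizer acts on its orientation line by $-1$. This gives the description of the quotient. Finally, $d^2=0$ on $\Mt$, since any finite set of generators injects into the algebra of some finite cover.
\end{proof}

\subsection{Killing cycles locally}

We need the following standard description of Reeb orbits on a contact connected sum; see \cite[Chapter 5]{Us}, \cite{Y1}, and \cite{La}. Fix an action bound, and take the sum at generic points using a sufficiently thin Weinstein handle. The forms change only near these points. The orbits below the action bound are the old ones, together with the iterates of one new hyperbolic orbit in the handle. These iterates have $\cz=2,4,6,\dots$.

\begin{lemma}\label{model}
Suppose $\Mt$ is tight. Given a compact set $X\subset\Mt$ and $E>0$, there are a contact form $\mu$ on $\Mt$ and an arbitrarily large constant $C$ such that:
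\begin{itemize}
\item $\mu<\alpha/2$ on $X$, and $\mu=C\alpha$ outside a compact set;
\item every orbit of $\mu$ of action at most $E$ is nondegenerate and has degree at least $1$.
\end{itemize}
\end{lemma}

\begin{proof}
Enclose $X$ in the interior of a punctured sphere as above. Its boundary spheres separate $\Mt$. Cutting along them and filling in standard balls exhibits $\Mt$ as a contact connected sum $S^3\#W_1\#\cdots\#W_n$, with $X\subset S^3$. We allow $n=0$.

Give $S^3$ the form of an irrational ellipsoid, so small that it is less than $\alpha/2$ on $X$. Its orbits have $\cz\ge3$. Give each $W_i$ a form equal to $\alpha$ outside a compact set. The periods of these forms are bounded away from zero. After multiplying them by a large $C$, they have no orbits of action at most $E+1$. Now take the connected sums with thin handles at generic points of the added balls. The result is identified with $\Mt$ by a contactomorphism which is the identity on $X$ and outside a compact set.
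\end{proof}

For a generic $L'$-hyperbolic pair $(\alpha',J')$, write $\At=A^\circ_{L'}(\Mt)$. Let $\At(r,E)$ be the span of the monomials of action at most $E$ whose orbits all lie in $B_r$. It is essential that the constants in the next statement do not depend on $(\alpha',J')$.

\begin{proposition}\label{acyclic}
Suppose $\Mt$ is tight, and fix a nondegenerate pair $(\alpha,J)$ on $M$. For all $r,E$ there are $r',E',\delta>0$ with the following property. Let $(\alpha',J')$ be generic, $\delta$-close to $(\alpha,J)$, and $L'$-hyperbolic with $L'\ge E'$. Then every cycle $z\in\At(r,E)$ of degree at most $0$ is a constant plus $dy$, for some $y\in\At(r',E')$.
\end{proposition}

\begin{proof}
\emph{Step 1: the constants.} Let $D=D(E)$ and $B=B_{r+2D}$. Take $\mu$ from Lemma \ref{model} for the set $\overline B$ and the bound $E+1$. Take $C\ge1$ so large that $C\alpha$ has no orbit in $M$ of action at most $E+1$.

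Choose a smooth function $g$ on $\Mt$ which equals 1 on $\overline B$, exceeds 1 elsewhere, is constant outside a compact set, and satisfies $g\alpha>2\mu$. Choose $c\in(0,1)$ with $\mu>2c\alpha$. Choose $r_1\ge r+2D$ such that $g$ is constant and $\mu=C\alpha$ outside $B_{r_1}$. Put
\[
E'=E/c,\qquad r'=r_1+D(E'),\qquad\delta=\tfrac12\min\{1,\delta(E),\delta(E')\}.
\]

\emph{Step 2: passing to a finite cover.} Given $(\alpha',J')$, put $\beta=g\alpha'$. Then $\beta\ge\alpha'$ and $\beta>\mu>c\alpha'$. Choose a finite cover $Y$ of $M$ in which a very large ball embeds, of radius greater than $r'+D(E')$. Extend $\beta$ and $\mu$ from this ball to $Y$ as constant multiples of $\alpha'$ and $\alpha$.

An orbit of $\mu$ in $Y$ of action at most $E+1$ must meet $B_{r_1}$. If the embedded ball is large enough, it therefore lies in that ball and has degree at least 1. Perturb $\mu$, and $g$ away from $\overline B$, so that $\mu$ and $\beta$ are nondegenerate on $Y$. We take the perturbation $C^\infty$-small enough to preserve the inequalities above and the degree bound up to action $E$. We use $J'$ on $\xi$ throughout.

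Let $P$ be the path which descends linearly from $\beta$ to $\alpha'$, and then by rescaling from $\alpha'$ to $c\alpha'$. Let $P_1$ descend linearly from $\beta$ to $\mu$, and $P_2$ from $\mu$ to $c\alpha'$. Write $\Phi,\Phi_1,\Phi_2$ for the induced maps. By Lemma \ref{honest}, the differential of $A(Y,c\alpha')$ is geometric on orbits of $\alpha'$-action at most $L'$. By Lemma \ref{confine}, it agrees with that of $\At$ on $\At(r',E')$.

\emph{Step 3: $z$ is in the image of $\Phi$.} Let $S$ be the smallest set of orbits of $\alpha'$ in $\Mt$ which contains those in $B_r$ of action at most $E$, and contains the negative ends of every curve whose positive end is in $S$. Each further element of $S$ is a negative end of a building starting in $B_r$. So $S$ lies in $B_{r+D}$ by Lemma \ref{confine}, and is finite.

Up to reparametrizing $s$, the path $P$ defines the same almost complex structure as a path from $\beta$ to $\alpha'$ which is constant over $B$. Apply Lemma \ref{confine} with $\kappa_0=1$ to the shell $B\setminus\overline B_{r+D}$. Every building for $\beta$, for $P$, or for $c\alpha'$ with positive end in $S$ lies over $B$. It thus consists of curves for $(\alpha',J')$, and its negative ends are in $S$.

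Hence the good orbits in $S$ generate differential subalgebras of $A(Y,\beta)$ and $A(Y,c\alpha')$, and $\Phi$ maps the first to the second. The trivial cylinder is regular, so $\Phi(\gamma)$ is $\gamma$ plus a polynomial in orbits of smaller $\alpha'$-action. Therefore $\Phi$ is an isomorphism between these subalgebras, preserving the degree and the filtration by $\alpha'$-action. So $z=\Phi(z')$ for a cycle $z'$ of degree at most 0 and action at most $E$, whose orbits are in $S$.

\emph{Step 4: factoring through $\mu$.} Join $P$ to a concatenation of $P_1$ and $P_2$ by convex combinations, and then stretch the middle part to break the path. Over the shell $B_{r'}\setminus\overline B_{r_1}$, every form occurring in this family is a constant $\kappa\ge c$ times a form that is $\delta(E')$-close to $\alpha$. By Lemma \ref{confine}, all buildings for this family with positive end in $S$ lie over $B_{r'}$. In particular they lift to $\Mt$, so $\Phi_1$ preserves the degree of $z'$.

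Now $\Phi_1(z')$ is a polynomial of degree at most 0 in orbits of $\mu$ of action at most $E$. These orbits have positive degree, so $\Phi_1(z')$ is a constant. Theorem \ref{Pardon}(3) gives
\[
z-\Phi_2\Phi_1(z')=dKz' .
\]
The orbits of $y=Kz'$ lie in $B_{r'}$. Its monomials have $c\alpha'$-action at most $E$, hence $\alpha'$-action at most $E'$. So $y\in\At(r',E')$.
\end{proof}

\begin{lemma}\label{unit}
If $\Mt$ is tight, then $1$ is not exact in $\At$.
\end{lemma}

\begin{proof}
Suppose $1=dw$, where the orbits of $w$ lie in $B_r$. Take $D=D(L')$ from Lemma \ref{confine}, applied to the pair $(\alpha',J')$ itself. Embed a neighborhood of $\overline B_{r+D}$ in the standard $S^3$, and extend $(\alpha',J')$ from $\overline B_{r+D}$ to nondegenerate data on $S^3$. In both $S^3$ and $\Mt$, buildings starting at the orbits of $w$ lie over $B_{r+D}$. By Lemma \ref{honest}(a), $1=dw$ in the contact homology algebra of $S^3$. But the algebra of an irrational ellipsoid has only generators of even degree, so its unit is not exact. This is a contradiction.
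\end{proof}

\subsection{Proof of Theorem \ref{universal}}

Fix a nondegenerate form $\lambda$ on $M$.

\emph{The overtwisted case.} If $\Mt$ is overtwisted, then so is a finite cover $Y$. The contact homology of $Y$ vanishes by Yau \cite{Y2}; see also \cite{Pa}. So $1=dw$ in $A(Y,\lambda)$, where $w$ has action at most some $L$. Choose a generic $L$-hyperbolic pair on $M$ whose form is less than $\lambda$. Applying $\Phi$ on $Y$ shows that 1 is exact in $A^\circ_L(Y)$. By Lemma \ref{honest}(b), it is exact in $A^\circ_L(M)$. Hence $CH^\circ_*=0$.

\emph{The tight case.} Suppose $\Mt$ is tight, and let $L>0$. We will find a generic $L$-hyperbolic pair $(\alpha',J')$ with $\alpha'<\lambda$ such that $F=A^\circ_L(M)\subset A^\circ(M,\alpha')$ has two properties:
\begin{enumerate}[(I)]
\item every cycle of degree at most 0 in $F$ is homologous in $A^\circ(M,\alpha')$ to a constant;
\item 1 is not exact in $F$.
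\end{enumerate}
This suffices. Indeed, $\Phi:A^\circ(M,\lambda)\to A^\circ(M,\alpha')$ is a graded quasi-isomorphism sending elements of action at most $L$ into $F$, and $L$ is arbitrary.

Start with an $L$-hyperbolic pair $(\alpha,J)$ with $\alpha<\lambda$. We will take $(\alpha',J')$ generic, $L'$-hyperbolic, and $\delta$-close to $(\alpha,J)$, with $\alpha'=\alpha$ on a fixed neighborhood of the orbits of action at most $L$. The numbers $L'$ and $\delta$ are specified below. For small $\delta$, the Arzel\`a-Ascoli theorem shows that $\alpha$ and $\alpha'$ have the same orbits of action at most $L$.

Let $\widetilde F=A^\circ_L(\Mt)\subset\At$. Let $x_1,\dots,x_n$ represent the $\pi$-orbits of its generators, in order of nondecreasing action. This list does not depend on $\alpha'$. By Lemma \ref{confine}, there is an $r_0$, also independent of $\alpha'$, such that $x_i$ and $dx_i$ lie in $\At(r_0,L)$ for all $i$. Thus $dx_i$ is a polynomial of bounded length in a fixed finite set of translates of $x_1,\dots,x_{i-1}$.

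Let $\Omega=\Q[t,dt]$ be the polynomial de Rham algebra, with $dt$ of degree $-1$. Write $\mathrm{ev}_0,\mathrm{ev}_1$ for the evaluations at $t=0,1$. Let $\mathcal I$ be integration from $0$ to $t$ on $\At\otimes\Omega$, so that $d\mathcal I+\mathcal Id=\mathrm{id}-\mathrm{ev}_0$. We construct a $\pi$-equivariant map of differential algebras
\[
h:\widetilde F\to\At\otimes\Omega
\]
such that $\mathrm{ev}_0h$ is the inclusion, and $f=\mathrm{ev}_1h$ satisfies
\begin{equation}\label{connective}
f(x_i)=0\ \text{ if }|x_i|<0,\qquad f(x_i)\in\Q\ \text{ if }|x_i|=0 .
\end{equation}
Note that (\ref{connective}) makes $f$ vanish on all elements of negative degree and take constant values in degree 0.

Suppose $h$ is defined on the translates of $x_1,\dots,x_{i-1}$. Suppose also that $h(x_j)\in\At(r_j,E_j)\otimes\Omega$ for $j<i$, with $r_j,E_j$ independent of $\alpha'$. Put
\[
z=x_i+\mathrm{ev}_1\mathcal I\,h(dx_i),\qquad\text{so that}\qquad dz=f(dx_i).
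\]
Then $z\in\At(r,E)$, for some $r,E$ depending only on $r_0$, $L$, and the previous constants.

If $|x_i|>0$, set $y=0$. If $|x_i|\le0$, then $dx_i$ has negative degree, so $dz=0$. Proposition \ref{acyclic} then provides $y\in\At(r',E')$ of degree $|x_i|+1$ such that $z+dy$ is constant. The stabilizer of the orbit $x_i$ is finite, and it acts on $x_i$ and on $z$ by the same sign character. Averaging, we may assume that it acts on $y$ by this character too. This enlarges $r'$ by an amount independent of $\alpha'$. Define
\[
h(x_i)=x_i+\mathcal I\,h(dx_i)+d(ty),
\]
and extend equivariantly. Then $dh(x_i)=h(dx_i)$, $\mathrm{ev}_0h(x_i)=x_i$, and $f(x_i)=z+dy$. This gives (\ref{connective}), and bounds $r_i,E_i$ independent of $\alpha'$.

The recursion defining the constants has $n$ steps and does not involve $\alpha'$. We therefore run it first. Then we take $L'$ larger than every action bound, and $\delta$ smaller than every closeness bound, that occurred in it. With this choice of $(\alpha',J')$, the construction of $h$ is valid.

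By Lemma \ref{honest}(b), $h$ descends to a homotopy $F\to A^\circ(M,\alpha')\otimes\Omega$ from the inclusion to a map satisfying (\ref{connective}). Homotopic maps agree on homology, which proves (I).

If $|x_i|=1$, then $f(dx_i)=df(x_i)$ is an exact constant in $\At$. It is zero by Lemma \ref{unit}. So the unital algebra map $F\to\Q$ which equals $f$ on generators of degree 0, and vanishes on the other generators, annihilates all boundaries. This proves (II). \qed

\subsection{Proof of Theorem \ref{invariance}}

Let $(\alpha,J)$ be generic. By Theorem \ref{compact}(a),(b), the compactified moduli spaces of index 1 with at most one negative end consist of regular curves. So Theorem \ref{Pardon}(4) computes the constant and linear terms of $d$. The constant term of $dx$ is $m(x)$ times the signed count of planes at $x$. The linear term is $\partial x$, since a cylinder $u$ has $m(x)/m(u)$ inequivalent markers. Under (P) the constant terms vanish, and the linear part of $d^2=0$ is $\partial^2=0$.

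It remains to prove invariance. By (P), sending every orbit to zero defines an augmentation $\varepsilon_0:A^\circ\to\Q$, where $A^\circ=A^\circ(M,\alpha)$. So $CH^\circ_*\ne0$. By Theorem \ref{universal}, $A^\circ$ is $\Z$-graded, with $H_{<0}(A^\circ)=0$ and $H_0(A^\circ)=\Q$.

For $\fc$ nontrivial, let $N_{\fc}$ be the summand of $I/I^2$ generated by the orbits in $\fc$. For $\fc$ trivial, let $N_{\fc}$ be the module of K\"ahler differentials of $A^\circ$. In both cases $N_{\fc}$ is a differential $A^\circ$-module, free on the good orbits in $\fc$. It is semifree, because the differential of an orbit involves only orbits of smaller action. For a $\Z$-graded augmentation $\varepsilon$ of $A^\circ$, put
\[
L_{\fc}(\varepsilon)=N_{\fc}\otimes_{A^\circ}\Q_\varepsilon .
\]
Then $L_{\fc}(\varepsilon_0)=(C^{\fc}_*(\alpha),\partial)$.

\emph{The homology of $L_{\fc}(\varepsilon)$ is independent of $\varepsilon$.} Let $T\subset A^\circ$ be the differential subalgebra spanned by the elements of positive degree and the cycles of degree 0. The inclusion is a quasi-isomorphism, since $H_{<0}(A^\circ)=0$. Choose a semifree resolution $Q\to N_{\fc}$ over $T$. Then $Q\otimes_TA^\circ\to N_{\fc}$ is a quasi-isomorphism of semifree $A^\circ$-modules, hence a homotopy equivalence. Therefore
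\[
L_{\fc}(\varepsilon)\simeq Q\otimes_T\Q_{\varepsilon|_T}.
\]
But $\varepsilon|_T$ vanishes in positive degrees, and in degree 0 it factors through $H_0(A^\circ)=\Q$. So it does not depend on $\varepsilon$.

\emph{Comparing two pairs.} Let $(\alpha',J')$ be another generic pair satisfying (P), and mark its objects with primes. Rescaling $\alpha'$ does not change its complex, so we may assume $\alpha'<\alpha$. A path gives a graded quasi-isomorphism $\Phi:A^\circ\to A'^\circ$, and we claim that
\[
L_{\fc}(\varepsilon_0'\Phi)\to L'_{\fc}(\varepsilon'_0)
\]
is a quasi-isomorphism.

For $\fc$ nontrivial, $N_{\fc}\to N'_{\fc}$ is a quasi-isomorphism by Section \ref{pardon}. So $N_{\fc}\otimes_{A^\circ}A'^\circ\to N'_{\fc}$ is a homotopy equivalence of semifree modules, and the claim follows. For $\fc$ trivial, we use that a quasi-isomorphism of augmented Sullivan algebras over $\Q$ induces a quasi-isomorphism of linearizations \cite[\S2]{Ch}. Here Sullivan means free on a well ordered set of generators, with the differential of each generator involving only earlier ones. This holds for $A^\circ$ and $A'^\circ$ when the orbits are ordered by action.

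Combining the two steps,
\[
H_*(C^{\fc}(\alpha),\partial)=H_*L_{\fc}(\varepsilon_0)\cong H_*L_{\fc}(\varepsilon'_0\Phi)\cong H_*L'_{\fc}(\varepsilon'_0)=H_*(C^{\fc}(\alpha'),\partial').
\]
All these isomorphisms preserve the stated gradings. \qed

\end{document}
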